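\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title[Blow--up for the stochastic LLG equation]{Almost sure blow--up for the stochastic Landau--Lifshitz--Gilbert equation in three dimensions}
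\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Landau--Lifshitz--Gilbert equation in a bounded three dimensional domain, driven by a generic Stratonovich noise with at least two modes. No symmetry is assumed. For the Dirichlet problem in a strictly star--shaped domain we prove that every regular solution blows up with probability one, and that its lifetime has an exponential tail. In any smooth domain, with Dirichlet or Neumann conditions, blow--up has positive probability in arbitrarily short time, uniformly over data of bounded energy. A solution can then survive only if its energy tends to infinity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Motivations}

Most blow--up theorems for stochastic PDEs exhibit one favourable behaviour of the noise, and so yield a singularity with positive probability. The results on the Schr\"odinger equation, from \cite{DebDeb02} to \cite{MilRou26}, are of this kind. To reach probability one it is necessary to restart the argument from whatever state the solution is in after a failed attempt. When the energy is supercritical, very little is known about that state.

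Romito \cite{Rom14} overcame this difficulty for the viscous dyadic model. He showed that a bound on the energy alone is enough. A spell of quiet noise brings any state of bounded energy into a well--behaved class, a short impulse moves it to a set that leads to blow--up, and the energy returns to a bounded set for as long as the solution lives. His well--behaved class consists of almost positive sequences, and depends on the sign structure of the model.

Here we carry this strategy over to the basic equation of micromagnetics at positive temperature. It is a quasilinear system with no comparison principle, and a topological obstruction will take the place of positivity.

\subsection*{The stochastic Landau--Lifshitz--Gilbert equation}

Let $D\subset\R^3$ be a bounded smooth domain. The magnetisation $m:D\to\Sph^2$ evolves by
\begin{equation}\label{e:llg}
  dm=\bigl(\alpha\T(m)+\beta\,m\times\T(m)+b(m)\bigr)\,dt
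     +\sum_{k=1}^N h_k\times m\circ dW_k,
\end{equation}
where $\alpha>0$, $\beta\in\R$, the $W_k$ are independent Brownian motions, and
\[
  \T(m)=\Delta m+|\nabla m|^2m=-m\times(m\times\Delta m)
\]
is the tangential part of $\Delta m$. The term $b$ accounts for the stray field, the anisotropy and the applied field. For $\beta=0$ and $b=0$ one obtains the stochastic harmonic map flow.

Global weak martingale solutions were constructed in \cite{BrzGolJeg13,AloDebHoc14}, and singularities were observed numerically in \cite{BanBrzPro13}. The only blow--up theorem we know of is due to Hocquet \cite{Hoc19}. It concerns the harmonic map flow on a disc, with corotational data and a noise designed to preserve this symmetry, and it gives blow--up with positive probability. The restriction matters, since planar singularities appear to be unstable under perturbations that leave the corotational class \cite{BerWil13}. To our knowledge it has been open whether a noise without symmetries creates singularities, and whether it does so almost surely.

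Without noise, Chen and Ding \cite{CheDin90} proved blow--up for the harmonic map flow in dimension at least three. Ding and Wang \cite{DinWan07} did the same for $\beta\neq0$ in dimensions three and four. Both results need initial data with small energy in a non--trivial homotopy class. The noise can never produce such a state from a homotopically trivial one, and for the Neumann problem in a ball there are no such states at all.

\subsection*{Main results}

We work under a generic non--degeneracy condition that involves two noise fields at one point (Assumption~\ref{a:noise}). The results hold for all initial data, all $\alpha>0$ and $\beta\in\R$, and arbitrarily weak noise.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
 & Dirichlet, & Dirichlet or Neumann,\\
 & strictly star--shaped $D$ & any $D$\\\hline
blow--up with positive probability & yes & yes\\\hline
stationary regular solutions & none & none\\\hline
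blow--up with probability one & yes & unless energy $\to\infty$\\\hline
\end{tabular}
\end{table}

The main result is Theorem~\ref{t:main}. For the Dirichlet problem in a strictly star--shaped domain, for instance any smooth convex one, the lifetime $\tau$ of a regular solution starting from $m_0$ satisfies
\[
  \Prob[\tau>t]\leq C\bigl(1+\|\nabla m_0\|_{L^2}\bigr)\e^{-ct}.
\]
It rests on Theorem~\ref{t:positive}, which holds in every domain. That theorem bounds from below the probability of blow--up before any given time, in terms of the initial energy only. The remaining entries of the last column are Corollary~\ref{c:alternative}.

The argument also gives a deterministic result. Without noise, every smooth datum has arbitrarily small perturbations in $H^1$ that blow up in arbitrarily short time (Corollary~\ref{c:deterministic}). This includes the three dimensional Neumann problem with stray field.

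We do not exclude that the energy diverges in the cases not covered by Theorem~\ref{t:main}, so almost sure blow--up for the Neumann problem remains open. Our method gives no information in dimension two.

\subsection*{Methods}

The plan of the proof is that of \cite{Rom14}. It is implemented through four ingredients.

\subsubsection*{The noise is weak at small scales}
A random rotation, as in \cite{GolLeTra16}, turns \eqref{e:llg} into the deterministic equation with a subcritical force. For this equation, smallness of the scaled energy around a point propagates in time and to smaller scales (Lemma~\ref{l:main}). This adapts the partial regularity theory of Moser, Melcher and Wang \cite{Mos02,Mel05,Wan06}, and replaces the contraction lemma of \cite{Rom14}.

\subsubsection*{A local obstruction}
We localise the argument of \cite{DinWan07}. Suppose that the scaled energy is small at all points of a sphere. Then the map has a well defined Hopf class inside the sphere, and the flow preserves this class for a while. If the class is non--trivial, the solution must break down. No regularity bound is needed inside or outside the sphere.

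\subsubsection*{Tying a knot}
The Lie brackets of two generic noise fields generate all rotation fields on some ball. A short impulse can therefore insert a small Hopf map at a place where the solution is almost constant.

\subsubsection*{Recurrence}
In a star--shaped domain a Pohozaev identity bounds the energy by its dissipation. The solution then returns to bounded energy again and again, and each return gives a fresh chance of blow--up.

\subsection*{Structure of the paper}

Assumptions, the notion of solution and the change of variables are in Section~\ref{s:preliminary}. Sections~\ref{s:scales} and~\ref{s:knots} are deterministic, and contain the small scale estimate and the blow--up criterion. Section~\ref{s:rotations} describes the rotations that the noise can produce. The two theorems are proved in Section~\ref{s:blowup}.

\section{Preliminary results and definitions}\label{s:preliminary}

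The following two assumptions are in force throughout, except that the second is not used in Sections~\ref{s:scales} and~\ref{s:knots}. The outer normal of $D$ is denoted by $\nu$.

\begin{assumption}\label{a:data}
The fields $h_1,\dots,h_N$ belong to $C^\infty(\overline D;\R^3)$. The map $b:H^1(D;\Sph^2)\to L^2(D;\R^3)$ is measurable, with $b(m)\cdot m=0$ and $\|b(m)\|_{L^2}\leq b_0$ for a constant $b_0$. One of the following boundary conditions is imposed on $\partial D$:
\begin{itemize}
\item[(D)] $m=\gamma$ for a fixed $\gamma\in C^\infty(\partial D;\Sph^2)$, and $h_k=0$ for all $k$;
\item[(N)] $\partial_\nu m=0$, and $\partial_\nu h_k=0$ for all $k$.
\end{itemize}
\end{assumption}

The stray field operator is bounded on $L^2$ and $|m|=1$, so the usual lower order terms satisfy the condition on $b$.

\begin{assumption}\label{a:noise}
There are $h,h'$ in the linear span of $h_1,\dots,h_N$ such that
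\[
  \Gamma=\bigl(|h|^2,\ h\cdot h',\ |h'|^2\bigr):\overline D\to\R^3
\]
has non--zero Jacobian determinant at some point of $D$.
\end{assumption}

\begin{remark}
Let $\phi_1,\phi_2,\phi_3$ be scalar functions whose gradients are linearly independent somewhere. For $h=(\phi_1,0,0)$ and $h'=(\phi_2,\phi_3,0)$ the Jacobian is $4\phi_1^2\phi_3\det(\nabla\phi_i)$. Hence the assumption holds for an isotropic noise that contains three such spatial modes.

The assumption is open and dense among pairs of fields. Indeed, add to a given pair $s$ times a compactly supported pair that satisfies it at $x$. The Jacobian at $x$ becomes a non--zero polynomial in $s$.

Some condition is necessary. If $b=0$ and all $h_k$ are parallel to one unit vector $p$, then $m\equiv p$ is a global solution.
\end{remark}

\subsection{Notations}

We write $\|\cdot\|$ for the norm of $L^2(D)$, and $\zeta^\times$ for the matrix $p\mapsto\zeta\times p$. Constants $c,C>0$ may change from line to line. They depend only on $\alpha$, $\beta$, $D$ and the objects in the two assumptions. For $v\in H^1(D)$ set
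\[
  E(v;x,r)=\frac1r\int_{B(x,r)\cap D}|\nabla v|^2,
  \qquad
  \Phi(v;x,r)=\frac1r\int_D\e^{-|y-x|/r}|\nabla v(y)|^2\,dy,
\]
and $M_\rho(v;x)=\sup_{0<r\leq\rho}\Phi(v;x,r)$. Clearly
\begin{equation}\label{e:EM}
  E(v;x,r)\leq CM_\rho(v;x)\qquad\text{for }r\leq2\rho.
\end{equation}

\subsection{Definitions of solution}

A map $v:[s,t]\times\overline D\to\Sph^2$ is called \emph{regular} if it is continuous, belongs to $C([s,t];H^1)\cap L^2(s,t;H^2)$, and satisfies the boundary condition at almost every time.

\begin{definition}[Regular solution]\label{d:solution}
Let $W=(W_1,\dots,W_N)$ be a Brownian motion for a filtration $(\F_t)$ that satisfies the usual conditions. A \emph{regular solution} consists of a stopping time $\tau>0$ and a progressively measurable process $m$ with values in $L^2(D;\Sph^2)$ such that, almost surely,
\begin{itemize}
\item $m$ is regular on $[0,t]$ for every $t<\tau$,
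\item the It\^o form of \eqref{e:llg} holds in $L^2(D)$ on $[0,\tau)$.
\end{itemize}
\end{definition}

Our results bound $\tau$ for \emph{every} regular solution, and use neither existence, nor uniqueness, nor a Markov property. In particular they apply to the maximal lifetime of a strong solution with continuous paths in $H^2$. They also apply to the first time at which a weak martingale solution ceases to be regular.

\begin{definition}[Forced flow]
A \emph{forced flow} on $[s,t]$ with force $g\in L^2((s,t)\times D)$ is a regular map $v$ such that
\begin{equation}\label{e:forced}
  \partial_tv=\alpha\T(v)+\beta\,v\times\T(v)+g.
\end{equation}
\end{definition}

Let $v$ be a forced flow and let $\psi\geq0$ be Lipschitz on $\overline D$. Since $\partial_tv\cdot v=0$, an integration by parts gives
\[
  \frac12\frac{d}{dt}\int_D\psi|\nabla v|^2
  =-\int_D\psi\,\partial_tv\cdot\T(v)-\int_D\partial_tv\cdot(\nabla\psi\cdot\nabla)v.
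\]
The computation is justified by mollifying in time, and there is no boundary term under either (D) or (N). By \eqref{e:forced} and Young's inequality,
\begin{equation}\label{e:energy}
  \frac{d}{dt}\int_D\psi|\nabla v|^2+\alpha\int_D\psi|\T(v)|^2
  \leq C\int_{\{\psi>0\}}\frac{|\nabla\psi|^2}{\psi}|\nabla v|^2+C\int_D\psi|g|^2.
\end{equation}

\subsection{Removing the noise}

Let $R$ solve
\begin{equation}\label{e:R}
  dR=\sum_{k=1}^Nh_k^\times R\circ dW_k,\qquad R(0)=I.
\end{equation}
It has continuous paths in $C^2(\overline D;SO(3))$, see \cite{Kun90}. For $t\geq s$ set
\[
  R_s(t)=R(t)R(s)^{-1},\qquad \kappa_s(t)=\|R_s(t)-I\|_{C^2(\overline D)}.
\]
If $\sigma$ is a stopping time then, conditionally on $\sigma<\infty$, the process $R_\sigma(\sigma+\cdot)$ is independent of $\F_\sigma$ and has the law of $R$.

\begin{lemma}\label{l:gauge}
Let $(m,\tau)$ be a regular solution. Almost surely, for all $s<t<\tau$, the map $v=R_s^{-1}m$ is a forced flow on $[s,t]$ with $v(s)=m(s)$ and
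\begin{equation}\label{e:g}
  \|g\|\leq b_0+C\kappa_s\,(1+\|\nabla v\|).
\end{equation}
If moreover $t-s\leq1$, $\|\nabla m(s)\|\leq L$ with $L\geq1$, and $\int_s^t\kappa_s^4\leq\eta\leq1$, then
\begin{equation}\label{e:g4}
  \sup_{[s,t]}\|\nabla v\|\leq CL,
  \qquad
  \int_s^t\|g\|^4\leq C(t-s+\eta L^4).
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be the drift in \eqref{e:llg}. The product rule, applied after stopping when $\int\|F\|\,dt$ becomes large, gives $d(R^{-1}m)=R^{-1}F\,dt$ on $[0,\tau)$. Multiplying by $R(s)$ we get $\partial_tv=R_s^{-1}F$, simultaneously for all $s$.

Let $P_v$ be the orthogonal projection on $v^\perp$. Rotations preserve vector products, and
\[
  R_s^{-1}\T(R_sv)=\T(v)+P_vR_s^{-1}\Bigl(2\sum_j\partial_jR_s\,\partial_jv+(\Delta R_s)v\Bigr).
\]
This gives \eqref{e:forced} and \eqref{e:g}. On $\partial D$ we have $R_s=I$ in case (D) and $\partial_\nu R_s=0$ in case (N), so $v$ satisfies the boundary condition. The first bound in \eqref{e:g4} follows from \eqref{e:energy} with $\psi=1$ and Gronwall's lemma. The second then follows from \eqref{e:g}.
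\end{proof}

\section{Control of the small scales}\label{s:scales}

The first two lemmas are variants of estimates in \cite{Mos02,Mel05,Wan06}. We prove them in the form needed here. For a bounded smooth domain $O$ and $v\in H^2(O;\Sph^2)$ we shall use the Pohozaev identity
\begin{equation}\label{e:pohozaev}
  \int_O\T(v)\cdot(x\cdot\nabla)v
  =\frac12\int_O|\nabla v|^2
   +\int_{\partial O}\Bigl(\partial_\nu v\cdot(x\cdot\nabla)v-\frac12(x\cdot\nu)|\nabla v|^2\Bigr).
\end{equation}
It follows by integration by parts, because $\T(v)\cdot\partial_jv=\Delta v\cdot\partial_jv$.

\begin{lemma}\label{l:slice}
There is $\mu_0>0$ with the following property. Let $v\in H^2(B(x,r);\Sph^2)$ and
\[
  \mu=\frac1r\int_{B(x,r)}|\nabla v|^2+r\int_{B(x,r)}|\T(v)|^2.
\]
Then $E(v;y,s)\leq C\mu$ for all $y\in B(x,r/2)$ and $s\leq r/2$. If $\mu\leq\mu_0$, then also
\[
  r\int_{B(x,r/8)}|\nabla^2v|^2\leq C\mu.
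\]
\end{lemma}

\begin{proof}
By scaling we take $x=0$, $r=1$, and write $B_s=B(0,s)$. Fix $y\in B_{1/2}$ and let $E(s)=E(v;y,s)$. Identity \eqref{e:pohozaev} on $B(y,s)$, with the origin moved to $y$, gives
\[
  E'(s)=\frac2s\int_{\partial B(y,s)}|\partial_\nu v|^2
        -\frac2{s^2}\int_{B(y,s)}\T(v)\cdot\bigl((z-y)\cdot\nabla\bigr)v\,dz
  \geq-2\sqrt{\frac{\mu E(s)}{s}}.
\]
Hence $\sqrt{E(s)}\leq\sqrt{E(1/2)}+2\sqrt\mu$, which is the first claim.

For the second we use Hedberg's argument \cite{Hed72}. Let $F\in H^1(\R^3)$ be such that the mean of $|F|$ over every ball of radius $s$ is at most $a/s$, for all $s>0$. Let $G$ be the maximal function of $|\nabla F|$. Then $|F|\leq CsG+a/s$ almost everywhere, for all $s$. Optimising in $s$ gives $|F|^2\leq CaG$, so that
\begin{equation}\label{e:hedberg}
  \|F\|_{L^4}^2\leq Ca\|\nabla F\|_{L^2}.
\end{equation}
By the first claim this applies with $a=C\sqrt\mu$ to $F=\chi\nabla v$, for any smooth $0\leq\chi\leq1$ supported in $B_{1/4}$.

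Let $\frac18\leq s<s'\leq\frac14$ and let $s''$ be their midpoint. Choose $\chi$ equal to one on $B_{s''}$ and supported in $B_{s'}$, with $|\nabla\chi|\leq C/(s'-s)$. Set $X(s)=\|\nabla^2v\|_{L^2(B_s)}$. Use the interior estimate for the Laplacian, the bound $|\Delta v|\leq|\T(v)|+|\nabla v|^2$, and \eqref{e:hedberg}. For $\mu\leq1$ we obtain
\[
  X(s)\leq C\|\Delta v\|_{L^2(B_{s''})}+\frac{C\sqrt\mu}{s'-s}
      \leq C\sqrt\mu\,X(s')+\frac{C\sqrt\mu}{s'-s}.
\]
Take $\mu_0$ so small that $C\sqrt{\mu_0}\leq\frac14$, and iterate along $s_j=\frac14-2^{-j-3}$, $j\geq0$. Since $X$ is bounded, we get $X(\frac18)\leq C\sqrt\mu$.
\end{proof}

Let $v$ be a forced flow. For a cylinder $P_r=(t-r^2,t)\times B(x,r)$ in its domain set
\[
  \Theta(r)=\frac1{r^3}\int_{P_r}|\nabla v|^2,
  \qquad
  G(r)=\frac1r\int_{P_r}|g|^2.
\]
Both quantities are invariant under parabolic scaling. In \eqref{e:energy} take for $\psi$ the square of a cut--off function, and multiply by a cut--off in time. This gives
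\begin{equation}\label{e:local}
  \sup_{t-r^2/4\leq s\leq t}E(v(s);x,r/2)
  +\frac1r\int_{P_{r/2}}\bigl(|\T(v)|^2+|\partial_tv|^2\bigr)
  \leq C\bigl(\Theta(r)+G(r)\bigr).
\end{equation}

\begin{lemma}\label{l:decay}
There are $\theta\in(0,\frac1{16}]$ and $\epsilon_0>0$ such that, if $\Theta(r)\leq\epsilon_0$, then
\[
  \Theta(\theta r)\leq\tfrac12\Theta(r)+CG(r).
\]
\end{lemma}

\begin{proof}
For $p\in\Sph^2$ the system
\begin{equation}\label{e:linear}
  \partial_tw=\alpha\Delta w+\beta\,p\times\Delta w
\end{equation}
has constant coefficients and is strongly parabolic, uniformly in $p$. If $w$ solves it in $P_{1/2}$ and $\int_{P_{1/2}}|\nabla w|^2\leq1$, then $|\nabla w|+|\nabla^2w|\leq C$ in $P_{1/4}$. We fix $\theta\leq\frac1{16}$ so that
\begin{equation}\label{e:theta}
  \theta^{-3}\int_{P_\theta}|\nabla w|^2\leq\tfrac14
\end{equation}
for all such $w$.

Suppose that the statement fails for this $\theta$. After scaling, there are solutions $v_n$ of \eqref{e:forced} in $P_1=(-1,0)\times B_1$, with forces $g_n$, such that
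\begin{equation}\label{e:contra}
  \lambda_n^2:=\Theta_n(1)\leq\tfrac1n,
  \qquad
  \Theta_n(\theta)>\tfrac12\lambda_n^2+nG_n(1).
\end{equation}
Since $\Theta_n(\theta)\leq\theta^{-3}\lambda_n^2$, we have $\lambda_n>0$ and $G_n(1)/\lambda_n^2\to0$.

Let $p_n$ be the mean of $v_n$ on $P_{1/2}$, and $w_n=(v_n-p_n)/\lambda_n$. By \eqref{e:local}, $w_n$ is bounded in $H^1(P_{1/2})$, and $\nabla w_n$ is bounded in $L^\infty(-\frac14,0;L^2(B_{1/2}))$. Along a subsequence, $w_n\to w$ weakly in $H^1(P_{1/2})$ and strongly in $L^2(P_{1/2})$, while $v_n$ converges in $L^2(P_{1/2})$ to a constant $p\in\Sph^2$. We have
\[
  \partial_tw_n=\alpha\Delta w_n+\alpha\lambda_n|\nabla w_n|^2v_n
   +\beta\sum_j\partial_j(v_n\times\partial_jw_n)+\frac{g_n}{\lambda_n}.
\]
Hence $w$ solves \eqref{e:linear}, and so it satisfies \eqref{e:theta}.

We claim that $\nabla w_n\to\nabla w$ strongly in $L^2(P_{1/16})$. Given $\Lambda>1$, let $I_n$ be the set of $t\in(-16^{-2},0)$ at which $v_n(t)\in H^2(B_{1/2})$ and
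\[
  \int_{B_{1/2}}|\T(v_n(t))|^2\leq\Lambda\lambda_n^2.
\]
By \eqref{e:local} the complement of $I_n$ has measure at most $C/\Lambda$. It therefore contributes at most $C/\Lambda$ to $\int_{P_{1/16}}|\nabla(w_n-w)|^2$. For $n$ large and $t\in I_n$, Lemma~\ref{l:slice} gives $\|\nabla^2w_n(t)\|_{L^2(B_{1/16})}\leq C\sqrt\Lambda$. On $B_{1/16}$ we have the interpolation inequality
\[
  \|\nabla f\|_{L^2}^2\leq C\|f\|_{L^2}\bigl(\|\nabla^2f\|_{L^2}+\|f\|_{L^2}\bigr).
\]
Applied to $f=w_n(t)-w(t)$, it shows that the contribution of $I_n$ tends to zero. Since $\Lambda$ is arbitrary, the claim follows.

Dividing \eqref{e:contra} by $\lambda_n^2$ we now obtain $\theta^{-3}\int_{P_\theta}|\nabla w|^2\geq\frac12$, which contradicts \eqref{e:theta}.
\end{proof}

The next lemma will be used in two ways. With $t=\rho^2$ it creates smallness at all scales from smallness at one scale. With $t$ arbitrary it shows that smallness at all scales persists. Its hypothesis concerns a single centre $x$.

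\begin{lemma}[Main lemma]\label{l:main}
There is $\epsilon_1>0$ with the following property. Let $\epsilon\leq\epsilon_1$, $B(x,\rho)\subset D$ and $0<t\leq\rho^2$. Let $v$ be a forced flow on $[0,t]$ such that
\[
  \int_0^t\|g\|^4\leq\epsilon^2
  \qquad\text{and}\qquad
  \Phi(v(0);x,r)\leq\epsilon\quad\text{for }\sqrt t\leq r\leq\rho.
\]
Then $M_\rho(v(t);x)\leq C\epsilon$, and
\begin{equation}\label{e:dissipation}
  \int_0^t\int_D\e^{-|y-x|/\rho}|\T(v)|^2\,dy\,ds\leq C\epsilon\rho.
\end{equation}
\end{lemma}

\begin{proof}
Set $r_0=\sqrt t$. By the Cauchy--Schwarz inequality, the integral of $\|g\|^2$ over any time interval of length at most $r^2$ is at most $\epsilon r$.

Let $r\in[r_0,\rho]$. Use \eqref{e:energy} with $\psi(y)=\e^{-|y-x|/r}$, for which $|\nabla\psi|^2/\psi=\psi/r^2$. Since $t\leq r^2$, Gronwall's lemma gives
\begin{equation}\label{e:large}
  \sup_{s\leq t}\Phi(v(s);x,r)+\frac1r\int_0^t\int_D\psi|\T(v)|^2\leq C\epsilon.
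\end{equation}
This proves \eqref{e:dissipation}, and the required bound at the scales $r\geq r_0$.

Consider now the cylinders with top centre $(t,x)$. By \eqref{e:large} we have $\Theta(r_0)\leq C\epsilon$, and $G(r)\leq\epsilon$ for all $r\leq r_0$. If $\epsilon_1$ is small, Lemma~\ref{l:decay} and induction give $\Theta(\theta^jr_0)\leq C\epsilon$ with $C$ independent of $j$. Thus $\Theta(r)\leq C\epsilon$ for all $r\leq r_0$. By \eqref{e:local} and \eqref{e:large},
\[
  E(v(t);x,s)\leq C\epsilon\qquad\text{for all }s\leq r_0.
\]

Finally let $r<r_0$. The part of $\Phi(v(t);x,r)$ that comes from $B(x,r_0)$ equals
\[
  \frac1{r^2}\int_0^\infty\e^{-s/r}\int_{B(x,s\wedge r_0)}|\nabla v(t)|^2\,dy\,ds\le C\epsilon.
\]
The remaining part is at most $\Phi(v(t);x,r_0)$, because $r\mapsto r^{-1}\e^{-d/r}$ increases on $(0,d]$.
\end{proof}

\section{Knotted states}\label{s:knots}

Fix $x_0$ and $\rho$ with $B(x_0,4\rho)\subset D$, and let $U$ be the closed ball of centre $x_0$ and radius $\rho$. We define a homotopy class in $U$ by averaging, in the spirit of \cite{SchUhl83,BreNir95}.

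Let $\mathcal C=U\times[0,2]$, whose boundary is homeomorphic to $\Sph^3$. For a continuous $v:\overline D\to\Sph^2$ write $v_{x,r}$ for its mean on $B(x,r)$, with $v_{x,0}=v(x)$. Define $Av:\mathcal C\to\R^3$ by
\[
  Av(x,s)=
  \begin{cases}
    v_{x,s\rho},&0\leq s\leq1,\\
    (2-s)\,v_{x,\rho}+(s-1)\,v_{x_0,\rho},&1\leq s\leq2.
  \end{cases}
\]
The map $Av$ is continuous, and depends continuously on $v$ in the uniform norm. For $x\in U$ and $v\in H^1$,
\begin{equation}\label{e:poincare}
  \min_{0\leq s\leq2}|Av(x,s)|\geq1-C\sup_{r\leq2\rho}E(v;x,r)^{1/2}.
\end{equation}
Indeed $1-|v_{x,r}|$ is at most the mean of $|v-v_{x,r}|$ on $B(x,r)$. By Poincar\'e's inequality this mean is at most $CE(v;x,r)^{1/2}$. For $s\geq1$ we also use that $v_{x,\rho}$ and $v_{x_0,\rho}$ both lie within $CE(v;x,2\rho)^{1/2}$ of $v_{x,2\rho}$.

\begin{definition}
A continuous map $v:\overline D\to\Sph^2$ is \emph{knotted in $U$} if $Av$ does not vanish on $\partial\mathcal C$, and $Av:\partial\mathcal C\to\R^3\setminus\{0\}$ is not homotopic to a constant.
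\end{definition}

Knotted states with small scaled energy on $\partial U$ play the role of the sets that lead to blow--up in \cite{Rom14}.

\begin{proposition}\label{p:criterion}
There is $\epsilon_2>0$ with the following property. Let $v_0\in H^1$ be knotted in $U$, with $M_\rho(v_0;x)\leq\epsilon_2$ for all $x\in\partial U$. Then there is no forced flow on $[0,\rho^2]$ with $v(0)=v_0$ and $\int_0^{\rho^2}\|g\|^4\leq\epsilon_2^2$.
\end{proposition}

\begin{proof}
Suppose that $v$ is such a flow. By Lemma~\ref{l:main}, $M_\rho(v(t);x)\leq C\epsilon_2$ for all $x\in\partial U$ and $t\leq\rho^2$. Let $\epsilon_2$ be small. By \eqref{e:EM} and \eqref{e:poincare}, $Av(t)$ does not vanish on $\partial U\times[0,2]$. It does not vanish on the top of $\mathcal C$, where it is constant, nor on the bottom, where it has length one. Hence $t\mapsto Av(t)$ is a homotopy of maps $\partial\mathcal C\to\R^3\setminus\{0\}$, and $v(t)$ is knotted in $U$ for all $t\leq\rho^2$.

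Now fix one point $x\in\partial U$. On $B(x_0,4\rho)$ the weight $\e^{-|y-x|/\rho}$ is at least $\e^{-5}$. By \eqref{e:dissipation} and the bound on $M_\rho$, there is $t\in(0,\rho^2)$ such that $v(t)\in H^2$ and
\[
  \frac1\rho\int_{B(x_0,4\rho)}|\nabla v(t)|^2+\rho\int_{B(x_0,4\rho)}|\T(v(t))|^2\leq C\epsilon_2.
\]
Lemma~\ref{l:slice} gives $E(v(t);y,r)\leq C\epsilon_2$ for \emph{all} $y\in U$ and $r\leq2\rho$. By \eqref{e:poincare}, $Av(t)$ has no zero in the contractible set $\mathcal C$. So $v(t)$ is not knotted, a contradiction.
\end{proof}

We now show how to tie a knot by a rotation. Fix a smooth non--decreasing function $\chi$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. Set
\[
  \xi(x)=2\pi\chi(|x|)\frac{x}{|x|},
  \qquad
  \xi_{x_0,\ell}(x)=\xi\Bigl(\frac{x-x_0}{\ell}\Bigr),
  \qquad
  Q_{x_0,\ell}=\exp\bigl(\xi_{x_0,\ell}^\times\bigr).
\]
A rotation by $2\pi$ is the identity, so $Q_{x_0,\ell}=I$ outside $B(x_0,\ell)$. By scaling $\int|\nabla Q_{x_0,\ell}|^2\leq C\ell$. Therefore, for $\ell\leq\rho/2$ and $x\in\partial U$,
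\begin{equation}\label{e:Q}
  M_\rho(Q_{x_0,\ell};x)\leq C\sup_{r\leq\rho}\frac\ell r\e^{-\rho/(2r)}\leq C\frac\ell\rho.
\end{equation}

\begin{lemma}\label{l:tie}
There is $\epsilon_3>0$ with the following property. Let $w\in H^1(D;\Sph^2)$ and $S:\overline D\to SO(3)$ be continuous on $\overline D$, and let $\ell\leq\epsilon_3\rho$. Assume that
\[
  M_\rho(w;x)\leq\epsilon_3\ \text{ for all }x\in U,
  \qquad
  |S-Q_{x_0,\ell}|\leq\epsilon_3\ \text{ on }B(x_0,2\rho).
\]
Then $Sw$ is knotted in $U$.
\end{lemma}

\begin{proof}
Define $\widehat Q:\partial\mathcal C\to SO(3)$ as $Q_{x_0,\ell}$ on the bottom $U\times\{0\}$, and as $I$ elsewhere. This map is continuous.

On the bottom we have $|A(Sw)-\widehat Q\,Aw|\leq\epsilon_3$. At any other point of $\partial\mathcal C$, the operator $A$ integrates against a probability measure on the closure of $B(x_0,2\rho)$. This measure gives mass at most $8\epsilon_3^3$ to $B(x_0,\ell)$, because a ball centred on $\partial U$ meets $B(x_0,\ell)$ only if its radius exceeds $\rho/2$. Thus
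\[
  |A(Sw)-\widehat Q\,Aw|\leq\epsilon_3+16\epsilon_3^3<\tfrac12
  \qquad\text{on }\partial\mathcal C.
\]
By \eqref{e:EM} and \eqref{e:poincare}, $|Aw|\geq\frac12$ on all of $\mathcal C$. Hence $A(Sw)$ and $\widehat Q\,Aw$ are homotopic as maps $\partial\mathcal C\to\R^3\setminus\{0\}$. Moreover $Aw$ is homotopic to a constant $p\in\Sph^2$, so $A(Sw)$ is homotopic to $\widehat Qp$.

The rotation $\exp(\xi(x)^\times)$ is conjugation by the unit quaternion
\[
  \cos\bigl(\pi\chi(|x|)\bigr)+\sin\bigl(\pi\chi(|x|)\bigr)\frac{x}{|x|}.
\]
Thus $\widehat Q$ lifts to a map $\partial\mathcal C\to\Sph^3$ of degree $\pm1$. The map $\widehat Qp$ is the composition of this lift with the Hopf fibration $q\mapsto qp\bar q$. It therefore generates $\pi_3(\Sph^2)=\Z$.
\end{proof}

\begin{corollary}\label{c:deterministic}
Consider \eqref{e:llg} without noise, under (D) or (N). Let $m_0\in C^\infty(\overline D;\Sph^2)$ satisfy the boundary condition, and let $x_0\in D$. The smooth maps $Q_{x_0,\ell}\,m_0$ agree with $m_0$ outside $B(x_0,\ell)$, and converge to it in $H^1$ as $\ell\to0$. For $\ell$ small, every regular solution that starts from $Q_{x_0,\ell}\,m_0$ has $\tau\leq C\ell^2$.
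\end{corollary}

\begin{proof}
The convergence follows from $\int|\nabla Q_{x_0,\ell}|^2\leq C\ell$. Fix a small $\epsilon>0$ and set $\rho=\ell/\epsilon$. We have $M_\rho(m_0;x)\leq C\rho^2\|\nabla m_0\|_\infty^2$ for all $x$. For $\ell$ small, Lemma~\ref{l:tie} shows that $Q_{x_0,\ell}\,m_0$ is knotted in $U$. By \eqref{e:Q}, $M_\rho(Q_{x_0,\ell}\,m_0;x)\leq C\epsilon$ on $\partial U$. Now apply Proposition~\ref{p:criterion} with $g=b(m)$, for which $\int_0^{\rho^2}\|g\|^4\leq b_0^4\rho^2$.
\end{proof}

\section{The random rotations}\label{s:rotations}

We use the support theorem for stochastic flows \cite[Section 5.7]{Kun90} in the following form. Let $u:[0,t]\to\R^N$ be piecewise constant, and let $R^u$ solve $\dot R^u=\sum_ku_kh_k^\times R^u$ with $R^u(0)=I$. Then
\begin{equation}\label{e:support}
  \Prob\Bigl[\sup_{[0,t]}\|R-R^u\|_{C^2(\overline D)}<\delta\Bigr]>0
  \qquad\text{for every }\delta>0.
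\end{equation}
This also follows from \cite{LedQiaZha02} and the continuity of the It\^o--Lyons map, if \eqref{e:R} is viewed as a linear equation in the Banach algebra $\mathcal A=C^2(\overline D;\R^{3\times3})$.

By Assumption~\ref{a:noise}, $\Gamma$ is a diffeomorphism on some open set. The function $|h\times h'|^2=\Gamma_1\Gamma_3-\Gamma_2^2$ cannot vanish identically there. We can therefore fix a ball $B_*=B(x_*,r_*)$, and a neighbourhood $V\subset D$ of its closure, such that $\Gamma|_V$ is a diffeomorphism onto its image and $h\times h'\neq0$ on $V$.

\begin{lemma}\label{l:control}
For every $x_0\in B_*$ and $\ell\in(0,1]$ there is $S_{x_0,\ell}\in C^\infty(\overline D;SO(3))$ such that
\[
  S_{x_0,\ell}=Q_{x_0,\ell}\ \text{ on }B_*,
  \qquad
  |\nabla S_{x_0,\ell}|\leq\frac C\ell\ \text{ on }D,
\]
and such that, for all $t>0$ and $\eta>0$,
\[
  \Prob\Bigl[\|R(t)-S_{x_0,\ell}\|_{C^2(\overline D)}<\eta,\ \int_0^t\kappa_0^4<\eta\Bigr]>0.
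\]
\end{lemma}

\begin{proof}
\emph{Step 1: a Lie algebra.}
Let $\mathcal G$ be the closure in $\mathcal A$ of the group generated by the fields $\exp(sh_k^\times)$, $s\in\R$, $k\leq N$. Let
\[
  \mathfrak g=\bigl\{\zeta\in C^2(\overline D;\R^3):\exp(s\zeta^\times)\in\mathcal G\text{ for all }s\in\R\bigr\}.
\]
This set is closed and contains the $h_k$. In any Banach algebra,
\[
  \e^{X+Y}=\lim_n\bigl(\e^{X/n}\e^{Y/n}\bigr)^n,
  \qquad
  \e^{[X,Y]}=\lim_n\bigl(\e^{X/n}\e^{Y/n}\e^{-X/n}\e^{-Y/n}\bigr)^{n^2}.
\]
Since $[\zeta_1^\times,\zeta_2^\times]=(\zeta_1\times\zeta_2)^\times$, the set $\mathfrak g$ is a linear space, stable under pointwise vector products.

Set $n_1=h\times h'$, $n_2=h\times n_1$ and $n_3=h'\times n_1$. For $a,a'\in\{h,h'\}$ and any scalar function $f$,
\[
  a\times(a'\times fn_1)=-(a\cdot a')fn_1,
\]
because $a\cdot n_1=0$. By induction $f(\Gamma)n_1\in\mathfrak g$ for every polynomial $f$. Since $\mathfrak g$ is closed, the same holds for every $f\in C^\infty(\R^3)$. Taking vector products with $h$ and $h'$, we get $f(\Gamma)n_i\in\mathfrak g$ for $i=1,2,3$.

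\emph{Step 2: the target.}
The fields $n_1,n_2,n_3$ form a frame on $V$. Write $\xi_{x_0,\ell}=\sum_ia_in_i$ there. Fix $\varphi\in C_c^\infty(V)$ equal to one on $B_*$, and extend $f_i=(\varphi a_i)\circ(\Gamma|_V)^{-1}$ by zero to $\R^3$. Then $\|f_i\|_{C^1}\leq C/\ell$. The field $\zeta=\sum_if_i(\Gamma)n_i$ belongs to $\mathfrak g$, equals $\xi_{x_0,\ell}$ on $B_*$, and satisfies $|\nabla\zeta|\leq C/\ell$ on $D$. Thus $S_{x_0,\ell}=\exp(\zeta^\times)$ belongs to $\mathcal G$ and has the first two properties.

\emph{Step 3: the impulse.}
Some finite product of factors $\exp(sh_k^\times)$ lies within $\eta/2$ of $S_{x_0,\ell}$. It is the end point of $R^u$ for a piecewise constant control $u$. The equation for $R^u$ has no drift, so the control can be run at any speed without changing the set of values of $R^u$. Let the control vanish until time $t-\delta$, and run it during $[t-\delta,t]$. For $\delta$ small we have $\int_0^t\|R^u-I\|_{C^2}^4<\eta/2$. The conclusion follows from \eqref{e:support}.
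\end{proof}

\section{Blow--up}\label{s:blowup}

We first show that a bound on the energy gives a lower bound on the chance of blow--up. We then use this chance repeatedly.

\subsection{Blow--up with positive probability}

\begin{theorem}\label{t:positive}
Let Assumptions~\ref{a:data} and~\ref{a:noise} hold. For all $L\geq1$ and $T>0$ there is $p_0\in(0,1)$ with the following property. For every regular solution $(m,\tau)$ and every stopping time $\sigma$,
\[
  \Prob[\tau\leq\sigma+T\mid\F_\sigma]\geq p_0
  \qquad\text{a.s. on }\{\sigma<\tau,\ \|\nabla m(\sigma)\|\leq L\}.
\]
\end{theorem}

\begin{proof}
We choose three small parameters, in this order.
\begin{itemize}
\item The number $\epsilon\in(0,\frac12]$ is small in terms of $\epsilon_1,\epsilon_2,\epsilon_3$ and the constants $C$.
\item The radius $\rho$ is small in terms of $\epsilon$ and $L$, with $\rho\leq r_*/8$ and $2\rho^2\leq T\wedge1$. We set $\ell=\epsilon\rho$.
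\item The number $\eta\leq\epsilon$ is small in terms of $\epsilon$, $L$ and $\rho$.
\end{itemize}
We work on the event in the statement, and write $t_1=\sigma+\rho^2$, $t_2=\sigma+2\rho^2$.

\emph{Step 1: a ball with little energy.}
The finite set $\mathcal X=\rho\Z^3\cap B(x_*,r_*/2)$ has at least $c\rho^{-3}$ points. Moreover $\sum_{x\in\mathcal X}\e^{-|y-x|/\rho}\leq C$ for all $y$. Hence there is an $\F_\sigma$--measurable point $x_0\in\mathcal X$ with $\Phi(m(\sigma);x_0,\rho)\leq CL^2\rho^2$.

Let $U$ be the closed ball of centre $x_0$ and radius $\rho$. Moving the centre within $U$ changes the weight by a factor of at most $\e$. Thus
\begin{equation}\label{e:start}
  \Phi(m(\sigma);x,\rho)\leq CL^2\rho^2\leq\epsilon
  \qquad\text{for all }x\in U.
\end{equation}
Note that $B(x_0,4\rho)\subset B_*$, and that $U$ is at distance at least $r_*/4$ from $D\setminus B_*$.

\emph{Step 2: the favourable event.}
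Let $\mathcal N$ be the event on which
\[
  \int_\sigma^{t_1}\kappa_\sigma^4<\eta,
  \qquad
  \|R_\sigma(t_1)-S_{x_0,\ell}\|_{C^2(\overline D)}<\eta,
  \qquad
  \int_{t_1}^{t_2}\kappa_{t_1}^4<\eta.
\]
For each value of $x_0$, the first two conditions together have positive probability by Lemma~\ref{l:control}. The third is independent of them, and has positive probability by \eqref{e:support} with $u=0$. Since $\mathcal X$ is finite, $\Prob[\mathcal N\mid\F_\sigma]\geq p_0$ for a number $p_0>0$ that depends neither on the solution nor on $\sigma$.

It remains to prove that $\tau\leq t_2$ almost surely on $\mathcal N$. We argue path by path, and suppose that $\mathcal N$ occurs and $\tau>t_2$.

\emph{Step 3: smallness at all scales.}
Let $v=R_\sigma^{-1}m$ on $[\sigma,t_1]$, and $w=v(t_1)$. By Lemma~\ref{l:gauge}, $\|\nabla w\|\leq CL$ and
\[
  \int_\sigma^{t_1}\|g\|^4\leq C(\rho^2+\eta L^4)\leq\epsilon^2.
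\]
In view of \eqref{e:start}, Lemma~\ref{l:main} applies with $t=\rho^2$. It gives
\begin{equation}\label{e:w}
  M_\rho(w;x)\leq C\epsilon\qquad\text{for all }x\in U.
\end{equation}

\emph{Step 4: the knot.}
We have $m(t_1)=Sw$ with $S=R_\sigma(t_1)$. By \eqref{e:w} and Lemma~\ref{l:tie}, $m(t_1)$ is knotted in $U$.

Let $x\in\partial U$. We bound $M_\rho(S;x)$ by the contributions of $S-S_{x_0,\ell}$, of $S_{x_0,\ell}$ in $B_*$, and of $S_{x_0,\ell}$ outside $B_*$. Using \eqref{e:Q} and Lemma~\ref{l:control},
\[
  M_\rho(S;x)\leq C\eta^2\rho^2+C\epsilon+\frac{C}{\epsilon^2\rho^3}\,\e^{-r_*/(4\rho)}\leq C\epsilon,
\]
provided that $\rho$ is small. Since $|\nabla m(t_1)|\leq|\nabla w|+|\nabla S|$, we conclude that
\[
  M_\rho(m(t_1);x)\leq C\epsilon\leq\epsilon_2\quad\text{for all }x\in\partial U,
  \qquad
  \|\nabla m(t_1)\|\leq C(L+\ell^{-1}).
\]

\emph{Step 5: conclusion.}
By Lemma~\ref{l:gauge}, $R_{t_1}^{-1}m$ is a forced flow on $[t_1,t_2]$ that starts from $m(t_1)$. Its force satisfies
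\[
  \int_{t_1}^{t_2}\|g\|^4\leq C\bigl(\rho^2+\eta(L+\ell^{-1})^4\bigr)\leq\epsilon_2^2.
\]
This contradicts Proposition~\ref{p:criterion}.
\end{proof}

\begin{corollary}\label{c:alternative}
Under the assumptions of Theorem~\ref{t:positive}, every regular solution has $\Prob[\tau\leq T]>0$ for all $T>0$. Moreover
\[
  \lim_{t\to\infty}\|\nabla m(t)\|=\infty\qquad\text{a.s. on }\{\tau=\infty\}.
\]
In particular there is no stationary regular solution defined for all times.
\end{corollary}

\begin{proof}
For the first claim take $\sigma=0$ and $L$ large. For the second, fix an integer $L\geq1$ and let $p_0$ be given by the theorem with $T=1$. Set $\sigma_0=0$ and
\[
  \sigma_{j+1}=\inf\{t\geq\sigma_j+1:\ t<\tau,\ \|\nabla m(t)\|\leq L\},
\]
where $\inf\emptyset=\infty$. If $\sigma_{j+1}<\infty$ then $\tau>\sigma_j+1$. Hence, for $j\geq1$,
\[
  \Prob[\sigma_{j+1}<\infty]\leq(1-p_0)\,\Prob[\sigma_j<\infty].
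\]
So almost surely some $\sigma_j$ is infinite. On $\{\tau=\infty\}$ this means that $\|\nabla m(t)\|>L$ for all large $t$. Since $L$ is arbitrary, the second claim follows. It is incompatible with stationarity.
\end{proof}

\subsection{Blow--up with probability one}

We call $D$ \emph{strictly star--shaped} if, after a translation, $x\cdot\nu>0$ on $\partial D$.

\begin{theorem}\label{t:main}
Let Assumptions~\ref{a:data} and~\ref{a:noise} hold with the boundary condition (D), and let $D$ be strictly star--shaped. There are $c,C>0$ such that every regular solution $(m,\tau)$ satisfies
\[
  \Prob[\tau>t\mid\F_0]\leq C\bigl(1+\|\nabla m(0)\|\bigr)\e^{-ct},
  \qquad t\geq0.
\]
In particular $\Prob[\tau<\infty]=1$.
\end{theorem}

The missing ingredient is that the energy contracts on average, as long as the solution exists.

\begin{lemma}\label{l:recurrent}
Under the assumptions of Theorem~\ref{t:main} there are $\lambda\in(0,1)$ and $K\geq1$ such that, for every regular solution and every integer $n\geq0$,
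\[
  \E\bigl[\|\nabla m(n+1)\|\,\mathbf 1_{\{\tau>n+1\}}\bigm|\F_n\bigr]
  \leq\lambda\|\nabla m(n)\|+K
  \qquad\text{a.s. on }\{\tau>n\}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the dissipation controls the energy.}
Let $v\in H^2(D;\Sph^2)$ with $v=\gamma$ on $\partial D$. Write $x'$ and $\nabla'$ for the components of $x$ and $\nabla$ tangent to $\partial D$. The boundary integrand in \eqref{e:pohozaev} equals
\[
  \tfrac12(x\cdot\nu)|\partial_\nu v|^2+\partial_\nu v\cdot(x'\cdot\nabla')\gamma
  -\tfrac12(x\cdot\nu)|\nabla'\gamma|^2.
\]
Since $x\cdot\nu\geq c$, this is bounded below by $-C$. Hence $\|\nabla v\|^2\leq C+C\|\T(v)\|\,\|\nabla v\|$, and so
\begin{equation}\label{e:coercive}
  \|\nabla v\|^2\leq C\bigl(1+\|\T(v)\|^2\bigr).
\end{equation}

\emph{Step 2: intervals of small noise.}
Let $s<t<\tau$ and $v=R_s^{-1}m$. Combining \eqref{e:energy} for $\psi=1$ with \eqref{e:g} and \eqref{e:coercive}, we get
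\[
  \frac{d}{dt}\|\nabla v\|^2\leq-(c-C\kappa_s^2)\|\nabla v\|^2+C(1+\kappa_s^2).
\]
Also $\|\nabla m\|\leq\|\nabla v\|+C\kappa_s$. There are therefore constants $\bar\kappa,c_1,C_1>0$ such that, whenever $\kappa_s\leq\bar\kappa$ on $[s,t]$,
\begin{equation}\label{e:step}
  \|\nabla m(t)\|\leq\e^{-c_1(t-s)}\|\nabla m(s)\|+C_1.
\end{equation}

\emph{Step 3: counting the intervals.}
Set $s_0=n$ and
\[
  s_{j+1}=(s_j+1)\wedge\inf\{t>s_j:\kappa_{s_j}(t)\geq\bar\kappa\}.
\]
The increments $s_{j+1}-s_j$ are strictly positive, independent, identically distributed, and independent of $\F_n$. Let $J$ be the number of points $s_j$ in $[n,n+1)$. It is a renewal count, so it has finite mean. It is independent of $\F_n$, and its law does not depend on $n$.

On $\{\tau>n+1\}$ we apply \eqref{e:step} on the $J$ resulting subintervals of $[n,n+1]$, and obtain
\[
  \|\nabla m(n+1)\|\leq\e^{-c_1}\|\nabla m(n)\|+C_1J.
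\]
The lemma follows with $\lambda=\e^{-c_1}$ and $K=1+C_1\E[J]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Set $L=4K/(1-\lambda)$, and let $p_0$ be given by Theorem~\ref{t:positive} for this $L$ and $T=1$. As in the recurrence estimate of \cite{Rom14}, we follow a probability and a moment together. Define
\[
  q_n=\Prob[\tau>n\mid\F_0],
  \qquad
  a_n=\E\bigl[\|\nabla m(n)\|\,\mathbf 1_{\{\tau>n\}}\bigm|\F_0\bigr].
\]
Lemma~\ref{l:recurrent} gives $a_{n+1}\leq\lambda a_n+Kq_n$. By Theorem~\ref{t:positive} and Markov's inequality,
\[
  q_{n+1}\leq q_n-p_0\,\Prob\bigl[\tau>n,\ \|\nabla m(n)\|\leq L\bigm|\F_0\bigr]
  \leq(1-p_0)q_n+\frac{p_0}{L}\,a_n.
\]
Let $z_n=\max(q_n,2a_n/L)$. The two inequalities and the choice of $L$ imply
\[
  \frac{2a_{n+1}}{L}\leq\frac{1+\lambda}{2}\,z_n,
  \qquad
  q_{n+1}\leq\Bigl(1-\frac{p_0}2\Bigr)z_n.
\]
Thus $z_{n+1}\leq\vartheta z_n$, where $\vartheta=\max\bigl(\frac{1+\lambda}2,1-\frac{p_0}2\bigr)<1$. Since $z_0\leq1+\|\nabla m(0)\|$, we conclude that $q_n\leq\vartheta^n(1+\|\nabla m(0)\|)$ for all $n$. This proves the theorem.
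\end{proof}

\begin{remark}
The shape of $D$ and the Dirichlet condition were used only to prove \eqref{e:coercive}. That inequality fails in any geometry with harmonic maps of arbitrarily large energy, such as $(\cos kx_1,\sin kx_1,0)$ on a torus. In the remaining cases, Corollary~\ref{c:alternative} reduces almost sure blow--up to showing that the energy does not tend to infinity.
\end{remark}

\end{document}
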